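\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}

\title{Mixed Miyaoka--Yau inequalities \\ on smooth minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold of dimension $n$ with nef canonical class $K$ satisfies $(2(k+1)c_2-kc_1^2)\cdot K^{k-2}\cdot\chi^{n-k}\ge0$ for every $2\le k\le n$ and every nef class $\chi$. The constant is optimal for each $k$. The two ends of the range are Miyaoka's inequality and the Miyaoka--Yau inequality. The result comes from a sharp bound on the degrees of subsheaves of the cotangent bundle, which we obtain from a Monge--Amp\`ere equation and a complex Hessian equation.
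\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth minimal model, that is, a connected compact K\"ahler manifold of dimension $n\ge2$ whose canonical class $K=-c_1(M)$ is nef. For $1\le k\le n$, call a product $\Gamma=\chi_1\cdots\chi_{n-k}$ of nef classes \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] the $\chi_i$ are all equal to one class $\chi\in H^{1,1}(M,\mathbb R)$;
\item[(b)] $M$ is projective and the $\chi_i$ are classes of $\mathbb R$-divisors.
\end{enumerate}
Our main result is the following.

\begin{Th}\label{main}
For every $2\le k\le n$ and every admissible $\Gamma=\chi_1\cdots\chi_{n-k}$,
\begin{equation}\label{MYk}\tag{MY$_k$}
\big(2(k+1)c_2(M)-k\,c_1(M)^2\big)\cdot K^{k-2}\cdot\Gamma\ge0 .
\end{equation}
The inequality is strict if $\Gamma=\chi^{n-k}$ with $\chi$ K\"ahler and $k$ is smaller than the numerical dimension $\nu$ of $K$. For all $2\le k\le\nu\le n$ there are examples with equality and $K^k\cdot\Gamma>0$, so the constant cannot be improved.
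\end{Th}

We recall the terminology. A class is nef if it is a limit of K\"ahler classes, pseudoeffective if it contains a closed positive current, and big if it is the sum of a pseudoeffective class and a K\"ahler class. The numerical dimension $\nu$ is the largest integer with $K^\nu\ne0$.

The case $k=n$ is the Miyaoka--Yau inequality. It was proved by Yau \cite{Yau77} for ample $K$, by Tsuji \cite{Tsuji} and Zhang \cite{Zhang} for nef and big $K$, by Greb--Kebekus--Peternell--Taji \cite{GKPT} and Guenancia--Taji \cite{GT} for minimal projective varieties, and by Liu \cite{Liu} for all smooth minimal models. It carries no information when $\nu<n-2$. A version with $K^{n-2}$ replaced by $K^i\chi^{n-2-i}$, $i=\min(\nu,n-2)$, holds on minimal K\"ahler klt spaces by Zhang--Zhang--Zhang \cite{ZZZ}. The case $k=2$ is Miyaoka's inequality \cite{Miy}, which Iwai--Jinnouchi--Zhang \cite{IJZ} extended to the K\"ahler setting.

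The closest earlier work is that of M\"uller \cite{Mul}. For minimal projective klt varieties with $\nu\ge2$ and $H$ ample he proves
\[
\big(2(\nu+1)c_2-\nu c_1^2\big)\cdot(K+\varepsilon H)^{n-2}\ge0\qquad\text{for }0<\varepsilon\ll1,
\]
and he classifies the equality case. This determines the sign of the first nonzero coefficient of a polynomial in $\varepsilon$. The coefficients involving $K^{k-2}H^{n-k}$ with $k<\nu$ can be negative, as the examples in Theorem \ref{main} show. Theorem \ref{main} gives the optimal lower bound on $c_2\cdot K^{k-2}H^{n-k}$ in terms of $K^kH^{n-k}$ for each $k\le\nu$ separately. To our knowledge the range $2<k<\nu$ is new even when $K$ is ample. The first such case is $(8c_2-3c_1^2)\cdot K\cdot H\ge0$ on a fourfold.

Following ideas of Miyaoka and Langer \cite{Lan}, M\"uller reduces inequalities of this kind to a semistability property of the cotangent sheaf. This property goes back to \cite[Question 5.4]{Lan}; in \cite{Mul} it is stated as a conjecture and verified in certain cases. We prove the following sharp statement of this type for all $k$. For $k=n$ it is due to Enoki \cite{Eno}, and for $k=1$ it is Miyaoka's generic semipositivity.

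\begin{Th}\label{slope}
Let $1\le k\le n$, let $\Gamma=\chi_1\cdots\chi_{n-k}$ be admissible, and let $\alpha$ be a class such that $\alpha-K$ is nef, for instance $\alpha=K$. Every coherent subsheaf $\cF\subset\Omega^1_M$ of rank $r$ satisfies
\[
c_1(\cF)\cdot\alpha^{k-1}\cdot\Gamma\le\min\Big(\frac rk,1\Big)\,\alpha^k\cdot\Gamma .
\]
\end{Th}

When $1<k<n$ the polarization is not a power of a single class, and the curvature of a K\"ahler--Einstein or cscK metric no longer controls the degree. We use instead the positivity of $K-c_1(\cF)$. This class is pseudoeffective by Campana--P\u aun \cite{CP} and Cao--P\u aun \cite{CaoP}, and the main point is to bound its negative part.

Let $L$ be a line bundle and $0\ne s\in H^0(M,\Omega^r_M\otimes L^{-1})$ with $r\ge1$. Let $E$ be a prime divisor on a modification of $M$, given by $z_1=0$ near a general point. Expand the pullback of $s$ in wedge products of $dz_1/z_1,dz_2,\dots,dz_n$, and let $e_E(s)\ge0$ be the least order of vanishing along $E$ of the coefficients.

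\begin{Th}\label{negative}
For every K\"ahler class $\beta$ there are a modification $\pi:M'\to M$ and an $\mathbb R$-divisor $N=\sum a_iE_i$ with simple normal crossing support, possibly zero, such that
\[
\pi^*(K-c_1(L)+\beta)-N\ \text{ is nef}\qquad\text{and}\qquad 0<a_i<e_{E_i}(s)\ \text{ for all }i.
\]
\end{Th}

The proof of Theorem \ref{negative} uses an approximation theorem from the recent preprints of Trusiani \cite{Tru2} and Tosatti \cite{Tos}. For projective $M$ we include an argument that avoids them.

Our notation is as follows. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Delta_\omega=\tr_\omega dd^c$. Modifications are compositions of blow-ups with smooth centers. Divisors and line bundles are identified with their classes in intersection numbers. Given a Hermitian metric on $L$ with local weight $e^{-\lambda}$ and curvature $\ell=dd^c\lambda$, we attach to $s$ the global semipositive $(r,r)$-form
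\[
T_0=(\sqrt{-1})^{r^2}e^{\lambda}\,s\wedge\bar s .
\]
For a subsheaf $\cF\subset\Omega^1_M$ of rank $r\geq1$ we take $L=\det\cF$. The inclusion then gives a section $s$ which is decomposable at a general point.

\section{Proof of Theorem \ref{main}}

In this section we assume Theorems \ref{slope} and \ref{negative}. Letting $\beta\to0$ in the latter shows that
\begin{equation}\label{psef}
K-c_1(\cF)\ \text{ is pseudoeffective for every }\cF\subset\Omega^1_M .
\end{equation}
Let $\alpha,\beta_1,\dots,\beta_{n-2}$ be nef classes on a compact K\"ahler manifold $X$ of dimension $n$. Put $\Xi=\beta_1\cdots\beta_{n-2}$ and $d=\alpha^2\cdot\Xi$. Degrees and slopes $\mu$ are taken with respect to $\alpha\cdot\Xi$. We need Simpson's inequality \cite{Sim} for such polarizations.

\begin{Prop}[{\cite[Corollary 3.4]{CW} and \cite{NZ}; see also \cite[Proposition 9.4]{PRT}}]\label{BG}
If $\alpha$ and the $\beta_i$ are K\"ahler and $\cE$ is a stable Higgs bundle, then $2\ch_2(\cE)\cdot\Xi\le c_1(\cE)^2\cdot\Xi/\rk\cE$.
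\end{Prop}

The next lemma is a form of the Harder--Narasimhan argument of \cite{Miy,Lan}.

\begin{Lemma}\label{HN}
Assume $d>0$. Let $\cE$ be a Higgs bundle whose Higgs subsheaves have slope at most $b$ and whose torsion-free Higgs quotients have slope at least $a$. Then
\[
d\cdot2\ch_2(\cE)\cdot\Xi\le(a+b)\deg\cE-ab\,\rk\cE .
\]
\end{Lemma}

\begin{proof}
We use induction on the rank, for all $X$ at once. Fix a K\"ahler class $\eta$. A bound on the curvature of $\cE$ gives a constant $C$ such that $C\eta-c_1(\cS)$ is pseudoeffective for all subsheaves $\cS\subset\cE$. Hence, after adding $t\eta$ to $\alpha$ and to each $\beta_i$, the hypothesis holds with $a-O(t)$ and $b+O(t)$. So we may assume that all the classes are K\"ahler.

If $\cE$ is stable, Proposition \ref{BG} and the Hodge index theorem bound the left side by $\mu(\cE)^2\rk\cE$. This suffices, since $(\mu(\cE)-a)(\mu(\cE)-b)\le0$.

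Otherwise there is a saturated Higgs subsheaf $\cS$ of maximal slope with $0<\rk\cS<\rk\cE$. Both $\cS$ and $\cE/\cS$ satisfy the hypothesis with the same $a$ and $b$. On a suitable modification, $\cS$ induces a Higgs subbundle of the pullback of $\cE$. Exceptional divisors have degree zero for the pulled back classes, so this subbundle and its quotient still satisfy the hypothesis. Apply the induction hypothesis to both and add.
\end{proof}

We now prove \eqref{MYk}. By continuity we may assume that the $\chi_i$ are K\"ahler. Take $\alpha=K+\varepsilon\eta$ with $\eta$ K\"ahler, and $\Xi=\alpha^{k-2}\cdot\Gamma$, so that $d=\alpha^k\cdot\Gamma>0$. Consider Simpson's Higgs bundle
\[
\cE=\Omega^1_M\oplus\cO_M,\qquad(\xi,f)\longmapsto(0,1)\otimes\xi .
\]
Its nonzero saturated Higgs subsheaves are the sheaves $\cF\oplus\cO_M$ with $\cF\subset\Omega^1_M$ saturated. If $\cF$ has rank $r$, Theorem \ref{slope} gives
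\begin{equation}\label{mu}
\mu(\cF\oplus\cO_M)\le\frac{\min(r/k,1)}{r+1}\,d\le\frac d{k+1}.
\end{equation}
The quotients have nonnegative degree by \eqref{psef}. Lemma \ref{HN} with $a=0$ and $b=d/(k+1)$ yields
\[
(c_1(M)^2-2c_2(M))\cdot\alpha^{k-2}\cdot\Gamma\le\frac{K\cdot\alpha^{k-1}\cdot\Gamma}{k+1}.
\]
Letting $\varepsilon\to0$ gives \eqref{MYk}.

Suppose next that $\Gamma=\chi^{n-k}$ with $\chi$ K\"ahler and $k<\nu$. Then $d>0$ already for $\alpha=K$, and we use this class. The second inequality in \eqref{mu} is strict unless $r=k$. For $r=k$, choose $C>0$ with $C\chi-K$ nef. By \eqref{psef} and Theorem \ref{slope} for $k+1$,
\[
C(d-\deg\cF)\ge(K-c_1(\cF))\cdot K^k\cdot\chi^{n-k-1}\ge\frac{K^{k+1}\cdot\chi^{n-k-1}}{k+1}>0 .
\]
This bound does not depend on $\cF$. So Lemma \ref{HN} applies with some $b<d/(k+1)$, and \eqref{MYk} is strict.

Finally, let $M=B\times Y$, where $B$ is a compact ball quotient of dimension $k$ and $Y$ is a product of $\nu-k$ curves of genus two and $n-\nu$ elliptic curves. Let $\chi$ be the pullback of a K\"ahler class on $Y$. Then $\chi^{n-k}$ is a positive multiple of the class of $B\times\{y\}$, which has trivial normal bundle. Hence equality holds in \eqref{MYk}, and $K^k\cdot\chi^{n-k}>0$. \qed

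\section{Proof of Theorem \ref{slope}}

Let $(X,\chi)$ be a compact K\"ahler manifold of dimension $n$. Fix $1\le r<k\le n$ and put $q=k-r$. For a real $(1,1)$-form $\omega$, let $S_j(\omega)$ be the $j$-th elementary symmetric function of its eigenvalues with respect to $\chi$. The form is \emph{$k$-positive} if $S_1(\omega),\dots,S_k(\omega)>0$.

We use the following standard facts \cite{Gar}. At each point, the $k$-positive forms make up a convex cone $\mathcal C_k$, which is the connected component of $\{S_k>0\}$ containing $\chi$. This cone is preserved by adding semipositive forms, and $S_k^{1/k}$ is concave on it. Restriction to a hyperplane maps $\mathcal C_k$ into $\mathcal C_{k-1}$.

\begin{Lemma}\label{linear}
At a point of $X$, let $\omega$ be $k$-positive, let $\theta>0$, and let $T=(\sqrt{-1})^{r^2}s\wedge\bar s$ for a decomposable $(r,0)$-form $s\neq0$. Then $\omega^j\wedge\chi^{n-k}$ is strongly positive for $0\le j\le k$, and
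\[
T\wedge\theta^q\wedge\chi^{n-k}\le x^q\;T\wedge\omega^q\wedge\chi^{n-k},\qquad\text{where }\ x=\frac kq\cdot\frac{\theta\wedge\omega^{k-1}\wedge\chi^{n-k}}{\omega^k\wedge\chi^{n-k}}>0 .
\]
\end{Lemma}

\begin{proof}
Diagonalize $\omega$ with respect to $\chi$. Then $\omega^j\wedge\chi^{n-k}$ is diagonal. Its coefficients are positive multiples of $S_j$ of the restrictions of $\omega$ to the coordinate subspaces of codimension $k-j$, so they are positive.

Let $\xi$ be a unit covector and $\tau=\sqrt{-1}\,\xi\wedge\bar\xi$. Since $S_k(\omega-t\tau)=S_k(\omega)-tS_{k-1}(\omega|_{\ker\xi})$, we have
\[
\frac{S_k(\omega)}{S_{k-1}(\omega|_{\ker\xi})}=\sup\{t:\omega-t\tau\in\mathcal C_k\}.
\]
The right side does not decrease when a positive form is added to $\omega$. Apply this $r$ times, descending to the subspace $W=\ker s$ of codimension $r$. We find that $S_k(\omega+t\theta)/S_q((\omega+t\theta)|_W)$ is nondecreasing for $t\ge0$. Taking the logarithmic derivative at $t=0$ and using the concavity and homogeneity of $S_q^{1/q}$, we get
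\[
qx\ge\frac{d}{dt}\Big|_{t=0}\log S_q((\omega+t\theta)|_W)\ge q\Big(\frac{S_q(\theta|_W)}{S_q(\omega|_W)}\Big)^{1/q}.
\]
This is the claim, because $T\wedge\eta^q\wedge\chi^{n-k}$ is a fixed positive multiple of $S_q(\eta|_W)$ for every $(1,1)$-form $\eta$.
\end{proof}

The complex Hessian equation is solvable in the following sense \cite{DK,Sz}. Given a K\"ahler form $\omega_1$ and a smooth positive volume form $g$, there are a constant $c$ and a smooth function $w$ such that $\omega_1+dd^cw$ is $k$-positive and
\begin{equation}\label{hess}
(\omega_1+dd^cw)^k\wedge\chi^{n-k}=e^cg,\qquad\int_Xw\,\chi^n=0 .
\end{equation}
The solution is unique by the maximum principle, and depends continuously on $g\in C^\infty$ by the implicit function theorem.

\begin{Lemma}\label{approx}
Let $g$ be an integrable volume form which is positive almost everywhere. There are smooth functions $w_j$ such that $\omega_j'=\omega_1+dd^cw_j$ is $k$-positive and $(\omega_j')^k\wedge\chi^{n-k}-e^{w_j}g\to0$ in $L^1$.
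\end{Lemma}

\begin{proof}
Let $\mathcal K\subset L^1(X)$ consist of the functions $v$ with $\int v\,\chi^n=0$ and $\Delta_\chi v\ge-\sup\tr_\chi\omega_1$. By Green's formula, $\mathcal K$ is compact and its elements are uniformly bounded above. It is convex and is preserved by the heat semigroup $P_t$ of $\chi$.

Choose smooth positive volume forms $g_j\to g$ in $L^1$. Send $v\in\mathcal K$ to the solution of \eqref{hess} with $g$ replaced by $e^{P_{1/j}v}g_j$. This is a continuous map from $\mathcal K$ to itself, so by Schauder's theorem it has a fixed point $v_j$. Let $c_j$ be the corresponding constant.

Along a subsequence, $v_j$ and $P_{1/j}v_j$ converge in $L^1$ to some $v$. By the uniform upper bound, $e^{v_j}g$ and $e^{P_{1/j}v_j}g_j$ both converge to $e^vg$ in $L^1$. Integrating the equation shows that $c_j$ converges. Take $w_j=v_j+c_j$.
\end{proof}

The following estimate is a quantitative relative of the Bogomolov vanishing theorem. The integration by parts in its proof is the one used by Demailly \cite{Dem02}. Monge--Amp\`ere equations were applied to Bogomolov's theorem by Mourougane \cite{Mou}.

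\begin{Prop}\label{bog}
Let $0\ne s\in H^0(X,\Omega^r_X\otimes L^{-1})$ be decomposable at a general point. Let $N=\sum a_iE_i$ have simple normal crossing support, with $0<a_i<e_{E_i}(s)$. If the classes $\alpha$, $\chi$ and $\alpha-L-N$ are nef, then
\[
k\,(\alpha-L-N)\cdot\alpha^{k-1}\cdot\chi^{n-k}\ge(k-r)\,\alpha^k\cdot\chi^{n-k}.
\]
\end{Prop}

\begin{proof}
Adding a small K\"ahler class to $\alpha$ and to $\chi$, we may assume that the three classes contain K\"ahler forms $\omega_1$, $\chi$ and $\theta$ respectively. Let $\sigma_i$ be a section defining $E_i$, and give $\cO(E_i)$ a metric with curvature $\eta_i$. Choose the metric on $L$ so that $\omega_1-\theta=\ell+\sum a_i\eta_i$, and put
\[
T=\prod|\sigma_i|^{-2a_i}\,T_0 .
\]
Write $e_i=e_{E_i}(s)$. Take local coordinates in which the $E_i$ are the hyperplanes $z_i=0$. The coefficient of $dz_I$ in $s$ vanishes along $E_i$ to order at least $e_i-1$ if $i\in I$, and at least $e_i$ otherwise. With $D'$ denoting the $(1,0)$ part of the Chern connection, it follows that
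\begin{equation}\label{orders}
|s|\le C\prod|\sigma_i|^{e_i-1},\qquad|D'\sigma_j\wedge s|\le C|\sigma_j|\prod|\sigma_i|^{e_i-1}.
\end{equation}
In particular $|T|\le CG$, where $G=\prod|\sigma_i|^{2(e_i-a_i-1)}$ is integrable because $a_i<e_i$.

We claim that whenever $w$ is smooth and $\omega=\omega_1+dd^cw$ is $k$-positive,
\begin{equation}\label{ibp}
\int_Xe^w\,T\wedge\omega^q\wedge\chi^{n-k}\le\int_Xe^w\,T\wedge\theta^q\wedge\chi^{n-k}.
\end{equation}
For any smooth metric on $L$, direct differentiation gives
\[
dd^cT_0=\ell\wedge T_0+\tfrac1{2\pi}(\sqrt{-1})^{(r+1)^2}e^\lambda\,D's\wedge\overline{D's},\qquad D's=\partial s+\partial\lambda\wedge s .
\]
Thus $\int\ell\wedge T_0\wedge\Theta\le0$ for every closed strongly positive form $\Theta$ of bidegree $(n-r-1,n-r-1)$. By Lemma \ref{linear} we may take
\[
\Theta=\sum_{j=0}^{q-1}\omega^j\wedge\theta^{q-1-j}\wedge\chi^{n-k}.
\]
We apply this to the metric whose associated form is $T_\varepsilon=e^w\prod(|\sigma_i|^2+\varepsilon)^{-a_i}T_0$. Its curvature is $\omega-\theta-\sum a_i\gamma_{i,\varepsilon}$, where
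\[
\gamma_{i,\varepsilon}=\frac{\sqrt{-1}}{2\pi}\,\frac{\varepsilon\,D'\sigma_i\wedge\overline{D'\sigma_i}}{(|\sigma_i|^2+\varepsilon)^2}+\frac{\varepsilon\,\eta_i}{|\sigma_i|^2+\varepsilon}.
\]
By \eqref{orders}, $|\gamma_{i,\varepsilon}\wedge T_\varepsilon|\le C\varepsilon(|\sigma_i|^2+\varepsilon)^{-1}G$, which tends to zero in $L^1$. Dominated convergence gives $\int e^wT\wedge(\omega-\theta)\wedge\Theta\le0$, and this is \eqref{ibp}.

Now apply Lemma \ref{approx} to $g=T\wedge\theta^q\wedge\chi^{n-k}$. Put $m_j=(\omega_j')^k\wedge\chi^{n-k}$ and $m_j'=e^{w_j}g$, and let $x_j$ be the function of Lemma \ref{linear} for $\omega_j'$. That lemma and \eqref{ibp} give $\int x_j^{-q}m_j'\le\int m_j'$. Integrate the elementary inequality $qx+x^{-q}\ge q+1$ against $\min(m_j,m_j')$ to obtain
\[
q\int_Xx_jm_j+\int_Xm_j'\ge(q+1)\int_X\min(m_j,m_j').
\]
The first term equals $k\,[\theta]\cdot\alpha^{k-1}\cdot\chi^{n-k}$. The other two integrals tend to $\alpha^k\cdot\chi^{n-k}$, and the proposition follows.
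\end{proof}

We can now deduce Theorem \ref{slope} from Theorem \ref{negative}. By continuity we may assume that $\beta=\alpha-K$ is K\"ahler. Let $L=\det\cF$, and take $\pi:M'\to M$ and $N$ from Theorem \ref{negative}, so that $\pi^*(\alpha-L)-N$ is nef. If $r\ge k$, we only need $(\alpha-L)\cdot\alpha^{k-1}\cdot\Gamma\ge0$, which is clear. Let $1\le r<k$. As $N$ is effective, it suffices to prove
\begin{equation}\label{goal}
k\,(\pi^*(\alpha-L)-N)\cdot\pi^*(\alpha^{k-1}\cdot\Gamma)\ge(k-r)\,\alpha^k\cdot\Gamma .
\end{equation}
In case (a), this is Proposition \ref{bog} on $M'$.

In case (b), continuity and scaling reduce us to very ample classes $\chi_i$. Let $Y\subset M'$ be the intersection of the pullbacks of general divisors in these classes. By Bertini's theorem, $Y$ is a connected manifold of dimension $k$ which is transverse to the strata of $N$. The pullback $s_Y$ of $s$ to $Y$ is nonzero, because $r<k$ and the tangent space of $Y$ at a general point can be prescribed. It is decomposable. Logarithmic forms restrict to logarithmic forms, so $e_E(s_Y)\ge e_{E_i}(s)$ for each component $E$ of $E_i\cap Y$. Proposition \ref{bog} on $Y$, with $n=k$, gives \eqref{goal}. \qed

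\section{Proof of Theorem \ref{negative}}

The volume is continuous on the pseudoeffective cone and is positive exactly on the big classes \cite{Bou}. We need the following refinement of Fujita approximation.

\begin{Prop}[Trusiani, Tosatti]\label{fujita}
Let $D$ be a big class on $M$. There are modifications $\pi_m:M_m\to M$ and decompositions $\pi_m^*D=A_m+N_m$, with $A_m$ a K\"ahler class and $N_m$ an effective $\mathbb R$-divisor, such that
\[
A_m^n\to\vol(D),\qquad K_{M_m/M}\cdot A_m^{n-1}\to0,\qquad N_m\cdot A_m^{n-1}\to0 .
\]
\end{Prop}

The first two limits are \cite[Theorem B and Section 3]{Tru2}. They were conjectured by Li \cite{Li} and first proved for line bundles in \cite{Tru1}. The third follows from the first by the orthogonality estimate \cite[Theorem 4.1]{BDPP}, which holds on compact K\"ahler manifolds by the Morse inequality of \cite{Tos}.

If $M$ is projective, it is enough to prove Theorem \ref{negative} for rational ample $\beta$. The argument below then needs Proposition \ref{fujita} only for $\mathbb Q$-divisors $D$, and this case can be derived from published results.

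\begin{proof}[Proof of Proposition \ref{fujita} for a $\mathbb Q$-divisor on a projective minimal model]
Let $V=\vol(D)$. By \cite{BFJ}, the volume is differentiable at $D$, say with differential $n\gamma$, and $D\cdot\gamma=V$. Moreover, $(\pi_m)_*A_m^{n-1}\to\gamma$ for any decompositions $\pi_m^*D=A_m+N_m$ with $A_m$ nef, $N_m$ effective and $A_m^n\to V$.

For each $m$, choose a Fujita approximation of $D$ on a modification $X_1$, with ample part $P$ satisfying $P^n\ge V-m^{-2}$. By \cite{BCHM}, the big divisor $K_{X_1}+mP$ has a minimal model $X_2$. On a common resolution $X'$ we have $P+K_{X_1}/m=Q+R$, where $Q$ is nef and pulled back from $X_2$, and both $R\ge0$ and $K_{X'/X_1}$ are exceptional over $X_2$. Since $K_{X_1}$ is pseudoeffective,
\[
P^n\le Q^n\le\vol(D+K/m)=V+\tfrac nmK\cdot\gamma+o(1/m).
\]
The Khovanskii--Teissier inequality now gives
\[
K_{X'}\cdot Q^{n-1}=m(Q-P)\cdot Q^{n-1}\le m\big(Q^n-(P^n)^{\frac1n}(Q^n)^{1-\frac1n}\big)\le K\cdot\gamma+o(1).
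\]
By the negativity lemma, $D+K/m-Q$ is effective on $X'$. Fix $C$ such that $CD-K$ is big, and put $A_m=Q/(1+C/m)$. Then $D-A_m$ is equivalent to an effective divisor and $A_m^n\to V$. Hence $K\cdot A_m^{n-1}\to K\cdot\gamma$ and $D\cdot A_m^{n-1}\to V$, which gives the remaining two limits. A small perturbation by Kodaira's lemma makes $A_m$ ample.
\end{proof}

Write $\beta=5[\omega_0]$ with $\omega_0$ a K\"ahler form. As $K$ is nef, there is a smooth volume form $dV$ with $\kappa:=dd^c\log dV\ge-\omega_0$. Fix a metric on $L$. For $t\ge0$ put
\[
\theta=\kappa-\ell+(3+t)\omega_0,\qquad D_t=[\theta].
\]
Suppose that $D_t$ is big, and fix $\delta\in(0,\frac12)$ with $-\omega_0\le2\delta\theta\le\omega_0$. Take the approximations of $D_t$ from Proposition \ref{fujita}. We drop the index $m$ for the moment and set $B=K_{M_m/M}+N$.

Choose a K\"ahler form $\omega'\in A$, and define functions $\psi_N$ and $\psi_K$ with logarithmic poles by
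\[
\pi^*\theta+dd^c\psi_N=\omega'+[N],\qquad\pi^*dV=e^{\psi_K}(\omega')^n .
\]
By Yau's theorem with degenerate right hand side \cite{Yau78} (see also \cite{Pau}), the equation
\[
(\omega'+dd^cw)^n=e^{\delta w+\delta\psi_N+\psi_K}(\omega')^n
\]
has a bounded solution $w$ such that $\omega=\omega'+dd^cw$ has bounded coefficients and is a smooth K\"ahler form on the complement $U$ of the support of $B$. We regard $U$ as a Zariski open subset of $M$. The function $\varphi=w+\psi_N$ descends to a $\theta$-plurisubharmonic function on $M$, and on $U$ we have
\[
\omega=\theta+dd^c\varphi,\qquad\omega^n=e^{\delta\varphi}dV .
\]
Define
\[
f=\log|s|^2_\omega-(1-\delta)\varphi .
\]

\begin{Lemma}\label{key}
For every $c\in\mathbb R$,
\[
\int_{U\cap\{f>c\}}(\tr_\omega\omega_0-n)\,\omega^n\le2n\,B\cdot A^{n-1}.
\]
\end{Lemma}

\begin{proof}
We begin with a Bochner argument, as in \cite{Eno}. On $U$ the form $\rho=dd^c\log\omega^n=\kappa+\delta(\omega-\theta)$ satisfies $\rho+2\omega_0\ge0$. The eigenvalues of the mean curvature of $\Omega^r$ are sums of $r$ eigenvalues of $\rho$, so they are at most $\tr_\omega(\rho+2\omega_0)$. Therefore $\Delta_\omega\log|s|_\omega^2\ge\tr_\omega(\ell-\rho-2\omega_0)$ where $s\ne0$, and
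\begin{equation}\label{bochner}
\Delta_\omega f\ge\tr_\omega(\ell-\kappa-2\omega_0+\theta-\omega)\ge\tr_\omega\omega_0-n .
\end{equation}

Next we bound $f$ near $B$. Put $\psi=\psi_K+\psi_N$, so that $dd^c\psi=[B]-\eta$ with $\eta$ smooth. The form $|s|^2_\omega\,\omega^n$ is a constant multiple of $T_0\wedge\omega^{n-r}$, and $\omega$ and $w$ are bounded on $M_m$. Hence
\[
e^f=e^{-\varphi}\,\frac{|s|_\omega^2\,\omega^n}{dV}\le C_me^{-\psi}.
\]

Let $g_j=-2\psi-j$ and $h_j=\max(f,c,g_j)$. By the last bound, $h_j-g_j$ has compact support in $U$. Stokes' theorem gives
\[
\int_U\Delta_\omega h_j\,\omega^n=\int_U\Delta_\omega g_j\,\omega^n=2n\int_U\eta\wedge\omega^{n-1}=2n\,B\cdot A^{n-1}.
\]
On the other hand, \eqref{bochner} and Kato's inequality give, in the sense of measures,
\[
\Delta_\omega h_j\ge\mathbf 1_{\{f>\max(c,g_j)\}}(\tr_\omega\omega_0-n)-2\cdot\mathbf 1_{\{g_j\ge c\}}|\tr_\omega\eta| .
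\]
Both $\tr_\omega\omega_0$ and $|\tr_\omega\eta|$ are integrable against $\omega^n$, and $g_j\to-\infty$ on $U$. Letting $j\to\infty$ proves the lemma.
\end{proof}

We first show that $D_0$ is big. Letting $c\to-\infty$ in Lemma \ref{key} and using the Khovanskii--Teissier inequality, we get
\[
(A^n)^{1-\frac1n}([\omega_0]^n)^{\frac1n}\le\pi^*[\omega_0]\cdot A^{n-1}\le A^n+2B\cdot A^{n-1}.
\]
As $m\to\infty$ this gives $\vol(D_t)\ge[\omega_0]^n$. This holds for each rational $t\geq0$ such that $D_t$ is big. Since the volume is continuous, the set of $t\ge0$ with $D_t$ big is closed. It is also open and nonempty, so $D_0$ is big. From now on we take $t=0$ and restore the index $m$.

At a point where $\tr_{\omega_m}\omega_0\le n+1$ we have $\omega_m\ge\omega_0/(n+1)$. There $|s|^2_{\omega_m}$ is bounded above, and $e^{\delta\varphi_m}=\omega_m^n/dV$ is bounded below. So $f_m\le c_0$ at such points, with $c_0$ independent of $m$. In other words, $\tr_{\omega_m}\omega_0-n>1$ on $Z_m=\{f_m>c_0\}$. Lemma \ref{key} gives
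\begin{equation}\label{small}
\int_{Z_m}e^{\delta\varphi_m}dV\le2n\,B_m\cdot A_m^{n-1}\longrightarrow0 .
\end{equation}
We also have $\int_Me^{\delta\varphi_m}dV=A_m^n\to\vol(D_0)>0$. By the compactness of normalized $\theta$-plurisubharmonic functions, $\sup\varphi_m$ is therefore bounded. Passing to a subsequence, we may assume that $\varphi_m$ converges almost everywhere to a $\theta$-plurisubharmonic function $\varphi_\infty$, and that the integrals in \eqref{small} are summable. Then almost every point lies in only finitely many $Z_m$.

We claim that for every prime divisor $E$ on a modification $\widetilde M$ of $M$, the generic Lelong number of $\varphi_\infty$ along $E$ satisfies
\begin{equation}\label{lelong}
(1-\delta)\mult_E\varphi_\infty\le e_E(s).
\end{equation}
Let $\sigma$ define $E$, let $\widetilde\omega$ be a K\"ahler form on $\widetilde M$, and let $0<\tau<1$. For small $\varepsilon>0$, the current $\Theta=\widetilde\omega+\varepsilon\,dd^c|\sigma|^{2\tau}$ is K\"ahler outside $E$ and has bounded potentials. Near a general point of $E=\{z_1=0\}$ it is comparable to the cone metric $|z_1|^{2\tau-2}|dz_1|^2+\sum_{j\ge2}|dz_j|^2$.

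Diagonalizing $\Theta$ with respect to $\omega_m$ shows that $T_0\wedge\Theta^{n-r}\le C|s|^2_{\omega_m}\,\omega_m^r\wedge\Theta^{n-r}$, with $C$ depending only on $n$. Hence, almost everywhere outside $Z_m$,
\[
e^{-(1-\delta)\varphi_m}\,T_0\wedge\Theta^{n-r}\le Ce^{c_0}\,\omega_m^r\wedge\Theta^{n-r}.
\]
The integral of the right side is bounded independently of $m$, because non-pluripolar products of positive currents in fixed classes have bounded mass \cite[Section 1]{BEGZ}. By Fatou's lemma,
\[
\int_{\widetilde M}e^{-(1-\delta)\varphi_\infty}\,T_0\wedge\Theta^{n-r}<\infty .
\]
Near a general point of $E$, the forms $dz_1/z_1,dz_2,\dots,dz_n$ have $\Theta$-norms bounded below. So $|s|_\Theta^2\ge C^{-1}|z_1|^{2e_E(s)}$, and $T_0\wedge\Theta^{n-r}$ has density at least $C^{-1}|z_1|^{2e_E(s)+2\tau-2}$. Also $\varphi_\infty\le(\mult_E\varphi_\infty)\log|z_1|^2+C$. Finiteness of the integral forces $(1-\delta)\mult_E\varphi_\infty<e_E(s)+\tau$. Letting $\tau\to0$ proves \eqref{lelong}.

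To finish, put $u=(1-2\delta)\varphi_\infty$. By the choice of $\delta$, this function is $(\theta+\omega_0)$-plurisubharmonic. Demailly's regularization theorem \cite{Dem92} provides a $(\theta+2\omega_0)$-plurisubharmonic function $u'\ge u$ with analytic singularities. On a log resolution $\pi:M'\to M$ of these singularities,
\[
\pi^*(\theta+2\omega_0+dd^cu')=R+\sum a_i[E_i],
\]
where $a_i>0$, the divisor $\sum E_i$ has simple normal crossings, and $R$ is a closed positive current with bounded potentials. The class of $R$ is therefore nef, and $[\theta+2\omega_0]=K-c_1(L)+\beta$. By \eqref{lelong},
\[
0<a_i\le\mult_{E_i}u\le\frac{1-2\delta}{1-\delta}\,e_{E_i}(s),
\]
so $a_i<e_{E_i}(s)$. \qed

\medskip
We end with the limits of the result. We have not treated singular minimal models, nor classified the equality case for $k\ge\nu$; see \cite{Mul} for results on both in the projective setting. We also do not know whether \eqref{MYk} holds for distinct transcendental classes $\chi_i$ when $2<k<n-1$. Admissibility is used only in order to apply Proposition \ref{bog}.

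\end{document}
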